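\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Lbar}{\overline{\mathcal{L}}}
\newcommand{\J}{\mathcal{J}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{remark}[equation]{Remark}
\newtheorem{lemma}[equation]{Lemma}
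\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\title[Vanishing of hyperelliptic zeta functions]{Sharp bounds for the central vanishing of hyperelliptic zeta functions over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For $q=p^k$ odd, let $h_{q,s}$ be the supremum over all genera of the proportion of hyperelliptic curves over $\F_q$ whose zeta function vanishes at $s$. Ellenberg, Li and Shusterman proved that $h_{q,s}\ll q^{-1/276}$. At $s=\frac12$ we find the true size of $h_{q,s}$: for large $k$ it equals $(p-1)/(24q)$ if $k$ is even, and has order $q^{-2}$ if $k$ is odd. At an arbitrary point we obtain the exponent $1/4$.
\end{abstract}

\section{Introduction}

Let $q=p^k$ be a power of an odd prime. For $g\ge1$, let $B_g(\F_q)$ be the set of squarefree polynomials over $\F_q$ of degree $2g+1$ or $2g+2$. Each $f\in B_g(\F_q)$ defines a curve $y^2=f(x)$ of genus $g$, whose zeta function $Z_f(s)$ has all its zeros on the line $\Re s=\frac12$. For $s$ on this line, put
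\begin{equation}
\delta_{q,s}(g)=\frac{|\{f\in B_g(\F_q):Z_f(s)=0\}|}{|B_g(\F_q)|},\qquad h_{q,s}=\sup_{g\ge1}\delta_{q,s}(g).
\end{equation}
Counting equations is the same as counting curves with weight $1/|\Aut|$.

Ellenberg, Li and Shusterman \cite[Theorem 1.2]{ELS} proved that $h_{q,s}\ll q^{-1/276}$ for fixed $p$ and $s$. Our main result replaces this by the correct answer at the central point.

\begin{theorem}\label{thm:central}
There are absolute constants $k_0$ and $c>0$ with the following properties.
\begin{enumerate}
\item For every odd prime $p$ and every even $k\ge k_0$,
\[
h_{q,1/2}=\frac{p-1}{24\,q}.
\]
The supremum is attained at $g=1$, and $\delta_{q,1/2}(g)\ll e^{-ck}p/q$ for all $g\ge2$.
\item For fixed $p$ and large odd $k$,
\[
h_{q,1/2}\asymp_p q^{-2}.
\]
The supremum is attained at $g=2$, and $\delta_{q,1/2}(g)\ll_p e^{-ck}q^{-2}$ for all $g\ge3$.
\item For every odd square $q$ we have $h_{q,1/2}\ll q^{-1/2}$ with an absolute constant. This is sharp for $q=p^2$.
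\end{enumerate}
\end{theorem}

Call $s$ \emph{ordinary} (for $p$) if $p^s$ is algebraic and $v(p^s)\in\{0,v(p)\}$ for every $p$-adic valuation $v$ of $\overline\Q$. The Frobenius eigenvalues of an ordinary curve give zeros only at such points.

\begin{theorem}\label{thm:general}
Fix $p$ and $s$. As $k\to\infty$ we have
\[
h_{q,s}\ll q^{-1/4}.
\]
If $s$ is not ordinary, then $h_{q,s}\ll q^{-1}$.
\end{theorem}

The exponent $1$ is best possible by Theorem~\ref{thm:central}. We have not found the best exponent at ordinary points. It cannot always exceed $1/2$ (Remark~\ref{rem:lower}), and the bound $h_{q,s}\ll q^{-1/2+\varepsilon}$ for all $s$ remains open.

Most recent work concerns the limit $g\to\infty$ with $q$ fixed. There Bui and Florea \cite{BF} obtained more than $94\%$ nonvanishing at $s=\frac12$, and Li \cite{Li} showed that vanishing occurs infinitely often. Koymans, Pagano and Shusterman \cite{KPS} introduced a $2$-adic method that gives $100\%$ central nonvanishing for imaginary quadratic characters. Building on it, Shen \cite{Shen} proved that $\delta_{q,1/2}(g)\ll_q g^{-1/2000}$ for every odd $q$. These results do not control the supremum over $g$ as $q$ grows.

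In the $q$-aspect, the exponent of \cite{ELS} comes from the homological stability range of Ellenberg, Venkatesh and Westerland \cite{EVW}. Ma \cite{Ma} has improved the slope of that range to $1/5$. Inserted in the argument of \cite{ELS}, this gives an exponent of at most $1/10$. Wang's work on ratios of $L$-functions \cite{Wang} offers another route to a small power of $q$, and Kim \cite{Kim} has extended \cite{ELS} to superelliptic curves.

As in \cite{ELS}, there is a consequence for ranks.

\begin{corollary}\label{cor:rank}
Let $A$ be an abelian variety over $\F_q$. Uniformly in $g$, the proportion of $f\in B_g(\F_{q^m})$ for which the quadratic twist of $A$ by $f$ has positive rank over $\F_{q^m}(x)$ is $O_A(q^{-m/4})$. It is $O_A(q^{-m})$ if $A$ has no ordinary isogeny factor.
\end{corollary}

We keep the basic idea of \cite{ELS}: a zero at $s$ gives a Frobenius eigenvector in the $\ell$-torsion of the Jacobian, and such eigenvectors are points of a twisted Hurwitz space. We add two ingredients.

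The first is a bound $C^{i+1}\ell^{2i}$ for the $i$th Betti number of that space, with $C$ absolute. It lets us take $\ell$ as large as $q^{1/4}$, and it does not depend on the slope of the stable range. We prove it by restricting classes to the boundary of $\Mbar_{0,n+1}$, in the spirit of Arbarello and Cornalba \cite{AC}.

The second is a count of the same eigenvectors over the locus where the $p$-rank drops by one or two, uniformly in $g$. A central zero forces such a drop. We cover the locus by complete intersections and apply a variant, with coefficients, of the method of Hooley and Katz \cite{Hooley}. For fixed genus the count follows from the monodromy theorem of Achter and Pries \cite{AP}. For the frequency of non-ordinary curves in large genus, see the heuristics of \cite{CEZB} and, for $p=3$, the results of \cite{GTW}.

\section{Main Estimates and Proofs}

\subsection{Setup and notation}

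Let $\ell\ne p$ be an odd prime and let $a\in\F_\ell^\times$. For squarefree $f\in\F_q[x]$, let $J_f$ be the Jacobian of $y^2=f(x)$. Following \cite{ELS}, put
\[
m_a(f)=|\{R\in J_f[\ell](\Fpbar): R\neq0,\ \Frob_q R=aR\}|,
\]
and let $Q_{n,q}$ be the set of squarefree polynomials of degree $n$.

Write $P_d$ for the space of polynomials of degree at most $d$, viewed also as binary forms of degree $d$. Let $B=B_g\subset P_{2g+2}$ be the open set of squarefree forms. Then
\[
B(\F_q)=Q_{2g+1,q}\sqcup Q_{2g+2,q},\qquad |B(\F_q)|=q^{2g-1}|\GL_2(\F_q)|\asymp q^{2g+3}.
\]
Let $B^{(r)}\subset B$ be the closed subset where the $p$-rank is at most $g-r$. Let $\J\to B$ be the finite \'etale cover with fibers $J_f[\ell]$. Twisting $\J\setminus0$ by multiplication by $a$ gives a cover $\J_a$ with $m_a(f)$ rational points above $f$.

The letter $C$ denotes an absolute constant which may change from line to line. \'Etale cohomology is taken over $\Fpbar$, with $\Q_\lambda$-coefficients for a large auxiliary prime $\lambda$. We use the trace formula and Deligne's bound $q^{i/2}$ for the eigenvalues on $H^i_c$ \cite{WeilII} without further comment.

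\subsection{Rational points on twisted Hurwitz spaces}

\begin{proposition}\label{prop:hurwitz}
There is an absolute constant $c_1>0$ such that, for all $n\ge3$, $\ell\le c_1q^{1/4}$ and $a\in\F_\ell^\times$,
\[
\frac1{|Q_{n,q}|}\sum_{f\in Q_{n,q}}m_a(f)=1+O(\ell^2q^{-1/2}).
\]
\end{proposition}

Let $g=\lfloor(n-1)/2\rfloor$. Let $Y_n$ be the cover of the space $\Conf_n$ of monic squarefree polynomials with fibers $J_f[\ell]/\pm1$. The nonzero vectors form the Hurwitz space $X_n\subset Y_n$ of \cite{ELS}. We bound the Betti numbers of $Y_n(\C)$, beginning with a count of orbits.

For $\delta$ in a symplectic $\F_\ell$-space $H$ of dimension $2g$, write $\tau_\delta(v)=v+2\langle v,\delta\rangle\delta$.

\begin{lemma}\label{lem:orbits}
If $\delta_1,\dots,\delta_u$ are linearly independent, then the group generated by the $\tau_{\delta_j}$ has at most $3^u\ell^{2g-u}$ orbits on $H$.
\end{lemma}

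\begin{proof}
Given $v$, let $S=\{j:\langle v,\delta_j\rangle\ne0\}$. Apply powers of the $\tau_{\delta_j}$, $j\in S$, in increasing order. In this way we reach $v+\sum_{j\in S}c_j\delta_j$ whenever
\[
\prod_{j\in S}\Big\langle v+\sum_{i\in S,\ i<j}c_i\delta_i,\ \delta_j\Big\rangle\ne0 .
\]
This polynomial in $c$ has degree at most $|S|$ and is nonzero at $c=0$. A nonzero polynomial function of degree $d_1(\ell-1)+d_0$, with $0\le d_0<\ell-1$, is nonzero on a proportion at least $\ell^{-d_1}(1-d_0/\ell)\ge2^{-d_1(\ell-1)-d_0}$ of the points \cite{KLP}. So the orbit of $v$ has at least $(\ell/2)^{|S|}$ elements.

At most $\ell^{2g-u+|S|}$ vectors give the same $S$. Summing the reciprocal of the orbit size over all $v$ gives at most $\sum_S2^{|S|}\ell^{2g-u}=3^u\ell^{2g-u}$.
\end{proof}

\begin{lemma}\label{lem:growth}
For $n\ge3$ and $i\ge0$ we have $b_i(Y_n(\C))\le C^n\ell^{2i}$.
\end{lemma}

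\begin{proof}
Let $\M=\M_{0,n+1}$, the quotient of the ordered configuration space $\PConf_n(\C)$ by the affine group. We call the marked point $\infty$ the root. Let $H$ be the mod $\ell$ homology of the double cover branched at the $n$ points, and also at the root if $n$ is odd.

The functions on $H/\pm1$ form an $S_n$-equivariant complex local system $\mathcal L$ on $\M$, with finite monodromy. The affine group is homotopy equivalent to a circle, so it suffices to prove
\[
\dim H^i(\M,\mathcal L)^{S_n}\le C^n\ell^{2i}.
\]

Call a simple closed curve on the marked sphere \emph{even} or \emph{odd} according to the parity of the number of branch points on either side. An even curve has two lifts, with classes $\pm\delta$, and its Dehn twist acts on $H/\pm1$ as $\tau_\delta$. The lift of an odd curve is null-homologous.

The strata of $\Mbar=\Mbar_{0,n+1}$ are indexed by stable trees $T$, whose edges correspond to disjoint curves. We write $T\subset T'$ if $T$ is a contraction of $T'$. The open stratum is $\M_T=\prod_v\M_v$, where $\M_v$ has dimension $d_v=\operatorname{val}(v)-3$, and its closure is $\Mbar_T=\prod_v\Mbar_v$.

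Let $\Lbar$ be the underived direct image of $\mathcal L$ on $\Mbar$. Its restriction to $\M_T$ is the local system $W_T$ of invariants under the twists about the edges of $T$. Its restriction to $\Mbar_T$ is the direct image of $W_T$. Since the monodromy is finite, $W_T$ is a direct sum of exterior products $\boxtimes_v\rho_v$ of irreducible local systems.

\smallskip
\emph{Step 1: restriction to strata.}
The $t$th higher direct image of $\mathcal L$ on $\Mbar$ is the sum of the sheaves $\Lbar|_{\Mbar_T}$ over trees with $t$ edges, up to orientation characters. By the Leray spectral sequence, it suffices to bound the $S_n$-invariants in the sum of the groups $H^j(\Mbar_T,\Lbar)$, twisted by these characters, where $T$ has $t$ edges and $j+t=i$.

Filter $H^j(\Mbar_T,\Lbar)$ by the subspaces of classes that vanish on $\Mbar_{T'}$ for every $T'\supset T$ with more than a given number of edges. Each graded piece embeds, by restriction, in a sum of groups $H^j(\Mbar_{T'},\Lbar)$. Its image consists of classes that vanish on every boundary divisor of $\Mbar_{T'}$.

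These groups are summands of the cohomology of projective varieties with quotient singularities, so they are pure. By \cite[8.2.5]{HodgeIII}, a pure class vanishing on each boundary divisor vanishes on their union. It therefore comes from $H^j_c(\M_{T'},W_{T'})$.

Let $T''$ be obtained from $T'$ by contracting every edge that is not in $T$ and joins two trivalent vertices. Call a vertex of $T''$ \emph{active} if it is a vertex of $T'$ of valence at least $4$, and \emph{inert} otherwise. Restriction to $\Mbar_{T'}$ factors through $\Mbar_{T''}$, and amounts to replacing each inert factor $\Mbar_v$ by a point. By the K\"unneth formula, this kills every summand $\boxtimes\rho_v$ of $W_{T''}$ in which some inert $\rho_v$ is nontrivial.

Let $W_{T,T'}$ be the sum of the other summands. It is a direct summand of $W_{T'}$. We have shown that the graded pieces embed equivariantly in the sum, over $T'$, of the images
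\begin{equation}\label{eq:image}
I_{T,T'}=\operatorname{im}\big(H^j_c(\M_{T'},W_{T,T'})\to H^j(\Mbar_{T'},\Lbar)\big).
\end{equation}

\smallskip
\emph{Step 2: a lower bound for $j$.}
Call a vertex \emph{unramified} if all its half-edges, including legs, are even. Put $d_v^*=2$ if $v$ is unramified of valence $4$, and $d_v^*=d_v$ otherwise. We claim that
\begin{equation}\label{eq:degree}
I_{T,T'}\ne0\quad\Longrightarrow\quad j\ge\sum_{v\text{ active}}d_v^* .
\end{equation}
Since $\M_v$ is smooth and affine, $H^{j}_c(\M_v,\rho_v)=0$ for $j<d_v$. By the K\"unneth formula, it remains to show that $H^1(\Mbar_v,-)$ vanishes on the direct image of $\rho_v$ when $v$ is unramified of valence $4$.

The preimage of the corresponding four-holed sphere has two sheets. Let $\delta_1,\delta_2,\delta_3$ be the classes of three boundary curves of one sheet. They span an isotropic subspace $I$. Loops around the three punctures of $\M_v$ act as $\tau_{\delta_1+\delta_2}$, $\tau_{\delta_1+\delta_3}$ and $\tau_{\delta_2+\delta_3}$.

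The space of functions on $H$ has a basis of functions supported on a coset of $I$ and transforming by a character of $I$. On such a function, $\tau_\delta$ acts for $\delta\in I$ by $\exp(2\pi\sqrt{-1}\,\beta(\delta)\xi(\delta)/\ell)$, where $\beta$ and $\xi$ are linear forms on $I$. Invariance under the boundary twists means that each of $\delta_1,\delta_2,\delta_3$ is killed by $\beta$ or by $\xi$. Two of them are killed by the same form, and then so is their sum.

Thus $\rho_v$ has rank one and is ramified at no more than two points of $\Mbar_v=\P^1$. Its direct image has no $H^1$, which proves \eqref{eq:degree}.

\smallskip
\emph{Step 3: the rank of $W_{T,T'}$.}
Let $\Delta\subset H$ be spanned by the lifts of the even curves that are edges of $T''$ or lie in an inert piece. Functions in $W_{T,T'}$ are invariant under the twists about all these curves. By Lemma~\ref{lem:orbits},
\[
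\operatorname{rank}W_{T,T'}\le3^n\ell^{2g-\dim\Delta}.
\]

A vertex $v$ of $T''$ that is not unramified has $2g_v+2$ odd half-edges, and its preimage has genus $g_v$. For unramified $v$ put $g_v=0$. Let $b$ be the first Betti number of the dual graph of the double cover, cut along the preimages of the edges of $T''$. Then $g=b+\sum_vg_v$. Since $T''$ is a tree, $b$ is the number of even edges minus the number of unramified vertices.

The cutting curves span a subspace of dimension $b$. Modulo this subspace, the homology of the preimage of an inert piece is spanned by lifts of curves enclosing two odd half-edges. Hence
\[
2g-\dim\Delta\le b+\sum_{v\text{ active}}2g_v .
\]

Every edge of $T''$ lies in $T$ or meets an active vertex. So the right side is at most $t+\sum_{v\text{ active}}w_v$, where $w_v$ is $2g_v$ plus the number of even half-edges at $v$, minus $1$ if $v$ is unramified. We have $w_v=d_v+2$ if $v$ is unramified, and $w_v=d_v+1$ otherwise. In both cases $w_v\le2d_v^*$. By \eqref{eq:degree}, whenever $I_{T,T'}\ne0$ we get $2g-\dim\Delta\le t+2j\le2i$, and so
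\[
\operatorname{rank}W_{T,T'}\le3^n\ell^{2i}.
\]

\smallskip
\emph{Step 4: counting cells.}
Orient $T'$ away from the root, and let $r_v$ be the number of children of $v$. Then $\prod_v\PConf_{r_v}(\C)\to\M_{T'}$ is a trivial bundle. Integration along its fibers is therefore surjective on compactly supported cohomology, and it is equivariant.

Order the points of a configuration by real part and then by imaginary part. This divides $\PConf_r(\C)$ into the open cells of Fox and Neuwirth. A cell is given by a linear order together with one bit for each consecutive pair, recording whether the real parts agree.

An $S_n$-orbit of triples $(T,T',\text{cell})$ is thus given by a planar rooted tree with $n$ unlabelled leaves and at most $2n$ vertices, a subset of its edges, and $n-1$ bits. There are at most $C^n$ such orbits. Each contributes at most $\operatorname{rank}W_{T,T'}$ to the dimension of the invariant cellular cochains. Together with Step 3, this proves the lemma.
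\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hurwitz}]
Let $\Hur_n$ be the Hurwitz space of $n$-tuples of reflections in the dihedral group $G$ of order $2\ell$. The homology of $Y_n(\C)$ is the $G$-invariant part of the homology of $\Hur_n$, where for even $n$ we keep only the components with trivial boundary monodromy.

By \cite[Theorem 6.1]{EVW} and the proof of \cite[Proposition 2.7]{ELS}, multiplication by $\sum_\tau(\tau,\tau)$, summed over the reflections, is an isomorphism
\[
H_i(\Hur_n,\Q)\to H_i(\Hur_{n+2},\Q)\qquad\text{for } n\ge C(i+1),
\]
with $C$ independent of $\ell$. This map commutes with $G$ and preserves boundary monodromy. So we may assume $n\le C(i+1)$ in Lemma~\ref{lem:growth}, which gives
\begin{equation}\label{eq:betti}
b_i(X_n(\C))\le C^{i+1}\ell^{2i}\qquad(n\ge3,\ i\ge0).
\end{equation}
By \cite[Proposition 7.7]{EVW}, the same bound holds in characteristic $p$.

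The variety $X_n$ is smooth of dimension $n$. It is geometrically irreducible, because the monodromy group $\Sp_{2g}(\F_\ell)$ is transitive on nonzero vectors. By \cite[Lemma 2.3]{ELS}, the sum of $m_a(f)$ over $Q_{n,q}$ is $(q-1)|X_n^a(\F_q)|$ for a twist $X_n^a$ of $X_n$. Poincar\'e duality and \eqref{eq:betti} give
\[
\big|q^{-n}|X_n^a(\F_q)|-1\big|\le\sum_{i\ge1}C^{i+1}\ell^{2i}q^{-i/2}\ll\ell^2q^{-1/2}
\]
if $c_1$ is small. Since $|Q_{n,q}|=(q-1)(q^n-q^{n-1})$, the proposition follows.
\end{proof}

\subsection{Sums of Betti numbers}

From now on $n=2g+2$. We need a crude bound for the cohomology of $\J$ over subvarieties, exponential in $g$ and polynomial in $\ell$. We follow the procedure of Katz \cite{KatzBetti}. The extra difficulty is that $\J$ may be wildly ramified.

\begin{lemma}\label{lem:total}
Let $Z$ be a closed subset of $B$ or of $B\times\A^g$, defined by $e$ equations of degree at most $D$, where $D\ge2$. Then
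\[
\sum_i\dim H^i_c(Z\times_B\J)\le D^{C(g\log\ell+e)}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal D\to B$ be the \'etale cover, of degree $\ell^n$, that parametrizes colorings of the $n$ roots of the form $f$ with $\ell$ colors. We claim that, for every variety $W\to B$ over $\Fpbar$,
\begin{equation}\label{eq:euler}
\ell^2\chi_c(W\times_B\J)=\chi_c(W\times_B\mathcal D).
\end{equation}

By a theorem of Kato \cite[Theorem 0.2]{Kato}, which refines one of Deligne and Illusie, two sheaves have the same Euler characteristic if they have the same ranks and their pullbacks to every curve have the same Swan conductors. So let $\sigma$ be an element of wild inertia at a point of a curve mapping to $B$, and suppose that $\sigma$ has $c$ cycles on the roots.

It acts on each prime-to-$p$ Tate module of $J_f$ through a finite $p$-group, with a character that does not depend on the prime \cite[IX, 4.3]{SGA7}. The module $J_f[2]$ is obtained from the permutation module on the roots by removing two trivial composition factors. As $p$ is odd,
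\[
\dim J_f[\ell]^\sigma=\dim J_f[2]^\sigma=c-2 .
\]
Thus $\sigma$ has $\ell^{c-2}$ fixed points on $\J$ and $\ell^c$ on $\mathcal D$. The ranks are also in the ratio $1:\ell^2$, and \eqref{eq:euler} follows.

Split $B$ into two parts according to $\deg f$. Each part is a smooth closed subvariety of an affine space, with $O(g)$ variables and $O(g)$ quadratic equations. Indeed, adjoin the inverse of the leading coefficient and the coefficients of the minimal B\'ezout relation between $f$ and $f'$.

The complement of $Z$ is a union of $e$ principal open sets. By excision and Mayer--Vietoris, it suffices to treat the $2^e$ intersections $W$ of these open sets, including the whole ambient variety. Each $W$ is smooth and affine, with $O(g+e)$ variables and equations of degree at most $D+1$.

Write $s(W)$ for the total Betti number of $W\times_B\J$. For a general hyperplane $L$, restriction to $W\cap L$ is injective below the middle degree \cite[3.4.1]{KatzAffine}. Hence
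\[
s(W)\le|\chi_c(W\times_B\J)|+2s(W\cap L).
\]
Iterating, we are reduced to bounding the right side of \eqref{eq:euler} for linear sections of $W$.

For such a section $W'$, the variety $W'\times_B\mathcal D$ is a disjoint union of at most $\ell^n$ pieces. Each piece parametrizes factorizations of $f$ into a constant and $\ell$ monic polynomials of given degrees. Multiplying the factors along a balanced binary tree describes it with $O(g\log\ell)$ further variables and quadratic equations.

Finally, a subvariety of $\A^N$ defined by $M$ equations of degree at most $D+1$ satisfies $|\chi_c|\le2^M\binom{N+M}{M}(D+2)^N$ by \cite[Theorem 5.27]{AS}. Here $N,M\ll g\log\ell+e$, and the lemma follows.
\end{proof}

\subsection{Rational points over the non-ordinary locus}

\begin{proposition}\label{prop:prank}
There is an absolute constant $c_2>0$ such that, for $r\in\{1,2\}$, $g>r$, $\ell\le e^{c_2k}$ and $a\in\F_\ell^\times$,
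\[
\frac1{|B(\F_q)|}\sum_{f\in B^{(r)}(\F_q)}m_a(f)\ll_p q^{-r}.
\]
For $r=1$ the implied constant is $O(p)$.
\end{proposition}

We first write down equations. Put $\nu=(p-1)/2$. The Cartier operator acts on the differentials $h\,dx/y$, for $h\in P_{g-1}$, by
\[
\mathcal C_f(h)=\sum_{i=0}^{g-1}\big([x^{pi+p-1}]\,f^\nu h\big)^{1/p}x^i .
\]
The $p$-rank is the stable rank of $\mathcal C_f$.

Regard $\mu\in\A^g$ as the linear form on $P_{g-1}$ with $\mu(x^i)=\mu_i$, and set $\phi=\sum_i\mu_ix^{-i-1}$. For any nonzero $f\in P_n$, expand at infinity:
\[
\phi^pf^\nu=w+z,\qquad w\text{ a polynomial},\quad z=O(x^{-1}).
\]
Let $\Phi=(\Phi_0,\dots,\Phi_{g-1})$ be the coefficients of $x^{-1},\dots,x^{-g}$ in $z$. Writing $\res$ for the coefficient of $x^{-1}$, we have
\begin{equation}\label{eq:phi}
\sum_ih_i\Phi_i=\res(\phi^pf^\nu h)=\mu(\mathcal C_fh)^p\qquad\Big(h=\sum_i h_ix^i\Big).
\end{equation}
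So $\Phi=0$ if and only if $\mu$ kills the image of $\mathcal C_f$.

Since $2\nu=-1$ in $\F_p$ and $(\phi^p)'=0$, we may define
\begin{equation}\label{eq:eta}
\eta=2w'f+wf'=2f^{\nu+1}(wf^{-\nu})'=-(2z'f+zf').
\end{equation}
If $\Phi=0$, the last expression gives $\deg\eta\le\deg f-g-2$. When $\deg f=n$ the coefficient of $x^g$ cancels, so $\eta\in P_{g-1}$ in all cases. Moreover $f^\nu\eta=2(wf^{\nu+1})'$, so $\mathcal C_f\eta=0$. Put
\[
\Psi=\sum_{i=0}^{g-1}\mu_i\,[x^i]\eta ,
\]
which equals $\mu(\eta)$ when $\Phi=0$. The $\Phi_i$ and $\Psi$ are homogeneous in $f$ and have total degree at most $2p$. The $\Phi_i$ and $\eta$ involve $\mu$ only through the powers $\mu_i^p$.

Fix $r\in\{1,2\}$ and put $e=g+r-1$. Let $V_\mu\subset\P^n=\P(P_n)$ be defined by the $e$ equations $\Phi=0$ if $r=1$, and $\Phi=\Psi=0$ if $r=2$. Let $\P^\circ\subset\P^n$ be the image of $B$.

Represent a point of $\P^n$ by a monic polynomial $f=\prod_{j=1}^t(x-x_j)^{n_j}$ with distinct $x_j$. Call a point of $V_\mu$ \emph{degenerate} if the Jacobian matrix of the $e$ equations with respect to $x_1,\dots,x_t$ has rank less than $e$.

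\begin{lemma}\label{lem:transverse}
For every $\mu\ne0$ we have $\dim(V_\mu\cap\P^\circ)\le n-g$. For $\mu$ outside a constructible set of dimension at most $g-g/32$, the degenerate points of $V_\mu$ form a set of dimension at most $n-g-g/32$.
\end{lemma}

\begin{proof}
Fix the multiplicities $n_j$, and let $S$ be the space of tuples $(x_1,\dots,x_t)$. Put $n_\infty=n-\deg f$ and
\[
\kappa=n-t=n_\infty+\sum_j(n_j-1),
\]
so that $\dim S=n-\kappa$. We study the pairs $(\mu,f)\in\A^g\times S$ with $\Phi=0$.

\smallskip
\emph{Step 1: if $\eta\ne0$, then $d\Phi$ has rank $g$ along $S$.}
Since $z=O(x^{-g-1})$, differentiating \eqref{eq:phi} with respect to $x_j$ gives
\[
-\nu n_j\res\frac{(w+z)h}{x-x_j}=-\nu n_jw(x_j)h(x_j).
\]
If these all vanish, then $f$ divides $f'wh$, and hence $\eta h$. But $\deg(\eta h)\le\deg f-3$, so $h=0$.

It follows that the pairs with $\eta\ne0$ form a smooth variety $\mathcal X_S$ of dimension $n-\kappa$, which is smooth over $\A^g$.

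\smallskip
\emph{Step 2: the pairs with $\eta=0$.}
Here \eqref{eq:eta} gives $wf^{-\nu}=R^p$ for a rational function $R$. It has a pole of order at most $\lfloor\nu n_j/p\rfloor$ at $x_j$ and no other poles, and it vanishes at infinity. Since $g+1+\nu n=p(g+1)$, the identity $(\phi-R)^p=zf^{-\nu}$ gives
\[
\phi-R=O\big(x^{-g-1+\lfloor\nu n_\infty/p\rfloor}\big).
\]
So for given $f$, the vector $\mu$ lies in a linear space of dimension at most
\[
u=\lfloor\nu n_\infty/p\rfloor+\sum_j\lfloor\nu n_j/p\rfloor\le\kappa/2 .
\]
These pairs therefore form a set of dimension at most $n-\kappa/2$. As $R$ has at most $u$ poles, their projection to $\A^g$ has dimension at most $2u\le\kappa$.

For a squarefree form we have $u=0$, so $\eta=0$ forces $\mu=0$. Together with Step 1, this proves the first assertion.

\smallskip
\emph{Step 3: the differential of $\eta$.}
Let $\mathcal T$ be the relative tangent bundle of $\mathcal X_S\to\A^g$. We claim that $d\eta|_{\mathcal T}$ has rank at least $g/3-2\kappa$ at every point.

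At least $n-2\kappa$ of the $x_j$ are simple roots. Moving only these gives variations $\dot f=f\rho$ with $\rho=\sum c_j/(x-x_j)$. Put $\theta=\sum c_jw(x_j)/(x-x_j)$. Taking polynomial and fractional parts of $\nu(w+z)\rho$, we find
\[
\dot w=\nu(w\rho-\theta),\qquad\dot z=\nu(\theta+z\rho).
\]
So the variation lies in $\mathcal T$ exactly when $\theta=O(x^{-g-1})$. Such $\rho$ form a space of dimension at least $g+2-2\kappa$, and for them $\Theta=f\theta$ lies in $P_{g+1}$.

The variation of $wf^{-\nu}$ is $-\nu\theta f^{-\nu}$, so \eqref{eq:eta} gives
\[
2\dot\eta=\rho\eta+2\theta'f+\theta f'.
\]
Since $\eta\ne0$, the map $\rho\mapsto\Theta$ is injective on the subspace where $\dot\eta=0$. Let $\mathcal K\subset P_{g+1}$ be the image of this subspace. For two of its elements, eliminating $f'$ gives
\[
2(\Theta_1\Theta_2'-\Theta_1'\Theta_2)=\eta\cdot f(\theta_2\rho_1-\theta_1\rho_2).
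\]
The double poles of $\theta_2\rho_1-\theta_1\rho_2$ cancel, so $f(\theta_2\rho_1-\theta_1\rho_2)$ is a polynomial of degree at most $g$.

Choose $x_0$ with $\eta(x_0)\ne0$. Suppose that $\Theta_1$ and $\Theta_2$ vanish at $x_0$ to orders $o_1\not\equiv o_2\pmod p$. Then the left side vanishes there to order exactly $o_1+o_2-1$, so $o_1+o_2\le g+1$.

Hence the orders of vanishing in $(g/2,g+1]$ that occur in $\mathcal K$ lie in a single class mod $p$. This omits at least $g/3$ integers, so $\dim\mathcal K\le g+2-g/3$. The claim follows.

\smallskip
\emph{Step 4: degenerate points of $\mathcal X_S$.}
By Step 1 there are none if $r=1$. If $r=2$, they satisfy $\mu\circ d\eta|_{\mathcal T}=0$.

The variety $\mathcal X_S$, the bundle $\mathcal T$ and the map $\eta$ are all pulled back along $\mu\mapsto(\mu_i^p)$. In a local frame of $\mathcal T$ pulled back in the same way, the condition reads $\mu A=0$, where the matrix $A$ has zero derivative in the $\mu$-directions. These directions are tangent to $\mathcal X_S$, and the derivative of $\mu A$ along $\dot\mu$ is $\dot\mu A$.

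By Step 3, the Zariski tangent space of the locus $\mu A=0$ has codimension at least $g/3-2\kappa$ in that of $\mathcal X_S$. The locus therefore has at least this codimension.

\smallskip
\emph{Step 5: conclusion.}
If $\kappa>g/8$, all the pairs together have dimension at most $n-g/16$, by Steps 1 and 2. If $\kappa\le g/8$, the pairs with $\eta=0$ lie over a subset of $\A^g$ of dimension at most $g/8$, and the other degenerate pairs have dimension at most $n-g/12$.

There are finitely many $S$. So, away from a set of $\mu$ of dimension at most $g/8$, the degenerate pairs form a set of dimension at most $n-g/16$. Its fibers have dimension greater than $n-g-g/32$ only over a set of dimension at most $g-g/32$.
\end{proof}

The cover $\J_a/\pm1$ descends to $\P^\circ$. Let $\mathcal F$ be the direct image of $\Q_\lambda$ along this cover, and let $K$ be the extension of $\mathcal F$ by zero to $\P^n$.

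\begin{lemma}\label{lem:gysin}
Let $\mu$ be defined over a finite extension of $\F_q$. Suppose that the degenerate points of $V_\mu$ lie in a closed subset $\Sigma\subset V_\mu$ of dimension at most $d$, where $0\le d\le n-e$. Then there are Frobenius-equivariant isomorphisms
\[
H^i(V_\mu,K)(-e)\cong H^{i+2e}(\P^n,K)\qquad\text{for } i>n-e+d+1 .
\]
\end{lemma}

\begin{proof}
Let $\iota:V_\mu\to\P^n$ be the inclusion. The product of the localized Chern classes of the $e$ equations defines a Gysin map
\[
\gamma:\iota^*K(-e)[-2e]\to\iota^!K .
\]
It is functorial in $K$ and compatible with proper direct images. We first show that it is an isomorphism off $\Sigma$.

Let $\P^1[n]$ be the Fulton--MacPherson compactification of the ordered configuration space of $\P^1$ \cite{FM}, and let $\pi:\P^1[n]\to\P^n$ be the natural proper map. The boundary of $\P^1[n]$ is a divisor with normal crossings. The sheaf $\pi^*\mathcal F$ is tamely ramified along it, because everything lifts to characteristic zero \cite[XIII, 2.3]{SGA1}.

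Each boundary stratum maps smoothly onto the space of positions of the distinct roots. So, away from $\pi^{-1}\Sigma$, the equations of $V_\mu$ have independent differentials along every stratum.

By Abhyankar's lemma, $\pi^*K$ is \'etale locally pulled back along the smooth map given by the boundary coordinates. This map remains smooth on $\pi^{-1}(V_\mu\setminus\Sigma)$, which has codimension $e$. By relative purity, the Gysin map for $\pi^*K$ is an isomorphism there. As $K$ is a direct summand of $R\pi_*\pi^*K$, the same holds for $\gamma$ off $\Sigma$.

The complement of $V_\mu$ is a union of $e$ affine open sets, so Artin's vanishing theorem \cite[4.1]{BBD} has two consequences. First, $H^{m}(V_\mu,\iota^!K)\to H^m(\P^n,K)$ is an isomorphism for $m>n+e$. Second, $\iota^!K$ lies in perverse degrees at most $n+e$.

The source of $\gamma$ also lies in these degrees, since $\dim(V_\mu\cap\P^\circ)\le n-e$. So the cone of $\gamma$ lies in these degrees and is supported on $\Sigma$. It has no cohomology above degree $n+e+d$. Taking $m=i+2e$ gives the result.
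\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prank}]
Suppose first that $g<192$. By \cite[Theorem 1]{GP}, $B^{(r)}$ has pure codimension $r$, and each of its components has generic $p$-rank $g-r\ge1$.

Achter and Pries \cite{AP} prove that every component of a hyperelliptic stratum of positive $p$-rank has geometric monodromy $\Sp_{2g}(\F_\ell)$, for every odd $\ell\ne p$. This carries over to $B$, which is a torsor over the moduli stack under a connected group. So $\J_a$ is irreducible over each geometric component of $B^{(r)}$.

The number of components is $O_p(1)$. For $r=1$ it is $O(p)$, because $B^{(1)}$ is the zero set of the determinant of the Cartier--Manin matrix, which has degree $g\nu$. The set $B^{(r)}$ is defined by $O(1)$ equations of degree at most $p^{C}$. So, by Lemma~\ref{lem:total}, the cohomology below the top degree contributes at most
\[
p^{C\log\ell}q^{n+1-r-1/2}\le q^{n+1-r}
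\]
if $c_2$ is small. This proves the proposition for $g<192$.

Now let $g\ge192$. For $q'=q^j$, let $N_r(q')$ be the number of $\F_{q'}$-points of the variety of triples $(\mu,f,R)$ with $\mu\ne0$, $f\in B$, $[f]\in V_\mu$, and $R$ a point of $\J_a$ above $f$. We claim that
\begin{equation}\label{eq:asymptotic}
N_r(q')-(q'^g-1)\,q'^{-e}\,|\J_a(\F_{q'})|=O\big(q'^{\,n+3/2-g/64}\big),
\end{equation}
with a constant that may depend on $p$, $g$ and $\ell$, but not on $j$.

The number of points of $\J_a$ above the nonzero multiples of $f$ is $q'-1$ times the trace of Frobenius on $K$ at $[f]$. For $\mu$ outside the exceptional set of Lemma~\ref{lem:transverse}, apply Lemma~\ref{lem:gysin} with $d=n-g-g/32$. The Betti numbers of $V_\mu$ with coefficients in $K$ are bounded independently of $\mu$, by constructibility. So this $\mu$ contributes to the left side of \eqref{eq:asymptotic} at most
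\[
O\big(q'\cdot q'^{(n-e+d+1)/2}\big)=O\big(q'^{\,n-g+3/2-g/64}\big).
\]
There are $O(q'^{\,g-g/32})$ exceptional $\mu$. By the first assertion of Lemma~\ref{lem:transverse} and B\'ezout's theorem, each nonzero one contributes $O(q'^{\,n+1-g})$. This proves \eqref{eq:asymptotic}.

By the trace formula, the left side of \eqref{eq:asymptotic} equals $\sum_\omega\epsilon_\omega\omega^j$ for finitely many distinct complex numbers $\omega$ and nonzero integers $\epsilon_\omega$. Lemma~\ref{lem:total} gives $\sum_\omega|\epsilon_\omega|\le p^{Cg\log\ell}$. Since \eqref{eq:asymptotic} holds for all $j$, every $\omega$ satisfies
\[
|\omega|\le q^{n+3/2-g/64}\le q^{n-g/128}.
\]
For $j=1$ the left side is therefore at most $q^{Cc_2g}q^{n-g/128}\le q^n$ in absolute value, if $c_2$ is small.

For small $c_2$, the inequalities $3\le\ell\le e^{c_2k}$ also imply $\ell\le c_1q^{1/4}$. Proposition~\ref{prop:hurwitz} then gives $|\J_a(\F_q)|\ll q^{n+1}$, and we conclude that
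\[
N_1(q)\ll q^{n+1},\qquad N_2(q)\ll q^n
\]
with absolute constants.

If $\mathcal C_f$ has corank $b$, then $q^b-1$ nonzero vectors $\mu\in\F_q^g$ satisfy $\Phi=0$. Hence
\[
\sum_{f\in B^{(1)}(\F_q)}m_a(f)\le \frac{N_1(q)}{q-1}\ll q^n .
\]
Suppose that $f\in B^{(2)}(\F_q)$ and $b=1$. The nilpotent part of $\mathcal C_f$ has dimension at least $2$ and a one-dimensional kernel, so the kernel of $\mathcal C_f$ lies in its image. As $\eta$ lies in the kernel, every $\mu$ with $\Phi=0$ also satisfies $\Psi=0$. Separating the cases $b\ge2$ and $b=1$, we get
\[
\sum_{f\in B^{(2)}(\F_q)}m_a(f)\le\frac{N_1(q)}{q^2-1}+\frac{N_2(q)}{q-1}\ll q^{n-1}.
\]
Dividing by $|B(\F_q)|\asymp q^{n+1}$ completes the proof.
\end{proof}

\section{Application to nonvanishing of zeta functions}

We have $Z_f(s)=0$ exactly when $q^s$ is an eigenvalue of Frobenius on $J_f$. In particular $h_{q,s}=0$ if $p^s$ is transcendental.

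\begin{lemma}\label{lem:eigen}
Suppose that $f\in B_g(\F_q)$ and $Z_f(s)=0$.
\begin{enumerate}
\item If $\ell$ splits completely in $\Q(p^s)$, and $a$ is the reduction of $q^s$ at a prime above $\ell$, then $m_a(f)\ge\ell-1$.
\item If $s$ is not ordinary, then $f\in B^{(1)}$.
\item If $s=\frac12$ and $k$ is even, then $m_{\sqrt q}(f)\ge\ell^2-1$.
\item If $s=\frac12$ and $k$ is odd, then $g\ge2$ and $f\in B^{(2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $a$ is a root of the characteristic polynomial of Frobenius on $J_f[\ell]$. In (2), the Newton polygon has a slope other than $0$ and $1$.

Frobenius is semisimple, and the Weil pairing is nondegenerate on its $\sqrt q$-eigenspace. So that eigenspace has even dimension. If $k$ is even, it meets the Tate module in a saturated submodule of rank at least $2$, which gives (3). If $k$ is odd, $(T^2-q)^2$ divides the characteristic polynomial, which gives (4).
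\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $p^s$ is algebraic. By the prime ideal theorem, for large $k$ there is a prime $\ell$ that splits completely in $\Q(p^s)$ and satisfies $\frac12c_1q^{1/4}\le\ell\le c_1q^{1/4}$. Lemma~\ref{lem:eigen}(1) and Proposition~\ref{prop:hurwitz} give $\delta_{q,s}(g)\ll1/\ell\ll q^{-1/4}$ for every $g$.

Suppose that $s$ is not ordinary, and fix one split prime $\ell$. For $g\ge2$ and large $k$, Lemma~\ref{lem:eigen} and Proposition~\ref{prop:prank} give $\delta_{q,s}(g)\ll q^{-1}$. For $g=1$ the same bound holds, because the Hasse invariant is a nonzero polynomial in $f$ of degree $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
We begin with genus one. Orbits of binary quartics correspond to genus one curves with a divisor class of degree $2$. Over $\F_q$, such a curve is isomorphic to its Jacobian $E$. It has $|E(\F_q)|$ classes of degree $2$ and $|E(\F_q)|\,|\Aut E|$ automorphisms. Hence the proportion of $f\in B_1(\F_q)$ with $J_f\cong E$ is $1/(q|\Aut E|)$.

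Let $k$ be even. Each supersingular curve over $\Fpbar$ has exactly one $\F_q$-model with Frobenius $\sqrt q$, and all its automorphisms are defined over $\F_q$ (see \cite[\S4]{Schoof}). The Eichler--Deuring mass formula gives
\begin{equation}\label{eq:genusone}
\delta_{q,1/2}(1)=\frac{p-1}{24\,q}.
\end{equation}

(1) For $k$ larger than an absolute constant, choose an odd prime $\ell\ne p$ between $\frac14e^{c_2k}$ and $e^{c_2k}$. For $g\ge2$, Lemma~\ref{lem:eigen}(2),(3) and Proposition~\ref{prop:prank} give
\[
\delta_{q,1/2}(g)\ll\frac{p}{q\,\ell^2}\ll e^{-2c_2k}\,\frac pq
\]
with absolute constants. This is smaller than \eqref{eq:genusone} once $k\ge k_0$.

(2) Let $k$ be odd and large. Choose $\ell$ in the same range and split in $\Q(\sqrt p)$. Lemma~\ref{lem:eigen}(1),(4) and Proposition~\ref{prop:prank} give $\delta_{q,1/2}(1)=0$ and
\[
\delta_{q,1/2}(g)\ll_pe^{-c_2k}q^{-2}\qquad(g\ge3).
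\]
For $g=2$, the locus $B^{(2)}$ has codimension $2$, so $\delta_{q,1/2}(2)\ll_pq^{-2}$. It remains to prove the matching lower bound.

Take an elliptic curve over $\F_{p^2}$ with Frobenius $p$, and let $A_1$ be its Weil restriction to $\F_p$. This surface has a principal polarization $\vartheta$, and its Frobenius $F$ satisfies $F^2=p$. So $F$ is fixed by the Rosati involution, and $F(1+2F)=F+2p$ is totally positive. Thus $\vartheta\circ(F+2p)$ is a polarization, with kernel $A_1[F]\times A_1[1+2F]$.

The second factor has order $(4p-1)^2$, and $F$ acts on it as an integer. All its subgroups are therefore defined over $\F_p$. Dividing by a maximal isotropic one gives a superspecial surface $A_0$ over $\F_p$, with $F^2=p$ and with a polarization whose kernel is $A_0[F]\cong\alpha_p^2$.

We now use the family of Moret-Bailly \cite{MB}; see also \cite[\S2]{KO}. The subgroups $\alpha_p\subset A_0$ are parametrized by $\P^1$, and the polarization descends to a principal polarization on each quotient $A_0/\alpha_p$. The resulting family is not isotrivial, and all but finitely many of its members are Jacobians.

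The points of $\P^1(\F_q)$ thus give $\gg_pq$ pairwise non-isomorphic curves of genus $2$ over $\F_q$. Their Jacobians are isogenous to $A_0$, so they have the Frobenius eigenvalue $\sqrt q$. Automorphism groups in genus $2$ have bounded order, and the weighted number of all curves of genus $2$ is $q^3$. Hence $\delta_{q,1/2}(2)\gg_pq^{-2}$.

(3) We may assume that $q$ is large, and choose an odd prime $\ell\ne p$ between $\frac14c_1q^{1/4}$ and $c_1q^{1/4}$. Lemma~\ref{lem:eigen}(3) and Proposition~\ref{prop:hurwitz} give $h_{q,1/2}\ll\ell^{-2}\ll q^{-1/2}$. For $q=p^2$, the reverse inequality follows from \eqref{eq:genusone}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The twist by $f$ has positive rank exactly when $\Hom(J_f,A)\ne0$ over $\F_{q^m}$. By Tate's theorem, this means that $Z_f(s)=0$ for one of finitely many $s$ such that $q^s$ is a Frobenius eigenvalue of $A$. If $A$ has no ordinary factor, none of these $s$ is ordinary. Now apply Theorem~\ref{thm:general}.
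\end{proof}

\begin{remark}\label{rem:lower}
\normalfont
Choose $s$ so that $\alpha=p^s$ is a root of $T^2-T+p$. This point is ordinary. The order $\Z[\alpha^k]$ has conductor $\gg_p\sqrt q$ for infinitely many $k$. By Deuring's theorem \cite[\S4]{Schoof}, there are then $\gg_p\sqrt q$ elliptic curves over $\F_q$ with Frobenius eigenvalue $\alpha^k$. So $h_{q,s}\gg_pq^{-1/2}$ for these $k$, and the exponent $1/4$ in Theorem~\ref{thm:general} cannot be replaced by any number larger than $1/2$.
\end{remark}

\end{document}
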